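\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Rigid bodies in a Navier--Stokes fluid]
{A particle model for rigid bodies in an incompressible Navier--Stokes fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the equations of motion of rigid bodies in a viscous incompressible fluid from a gas of point particles with random elastic collisions. The boundary condition is part of the conclusion: it is no-slip, Navier slip or perfect slip according to the frequency of the collisions with the solids. The convergence holds with a rate, in dimensions two and three and for bodies of any smooth shape, as long as the limit is smooth and the solids do not touch.
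\end{abstract}

\maketitle

\section{Introduction}

The motion of a solid in a viscous fluid is described by the Navier--Stokes equation, by Newton's laws for the solid, and by a boundary condition which couples them. To deduce this system from a dynamics of molecules is a natural part of Hilbert's sixth problem. As far as we know, it has not been obtained from any particle system, deterministic or random, nor from a kinetic equation.

Much is known in the absence of solids. The Euler equations were derived from particle systems with conservative noise by Lachowicz and Pulvirenti \cite{lp} and by Olla, Varadhan and Yau \cite{ovy}. The incompressible Navier--Stokes equation was derived from lattice gases on a torus by Esposito, Marra and Yau \cite{emy}, Quastel and Yau \cite{qy}, and Beltr\'an and Landim \cite{bl}; see also \cite{wa}. Deng, Hani and Ma \cite{dhm} obtained it, again on a torus, from dilute hard spheres.

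Fixed walls have been treated starting from the Boltzmann equation. Masmoudi and Saint-Raymond \cite{ms}, Jiang and Masmoudi \cite{jm} and Guo, Jung and Zhou \cite{gjz} showed that Maxwell's reflection law leads to the no-slip or to the Navier condition, depending on the ratio between the accommodation coefficient and the Knudsen number. Moving bodies have been treated in other regimes, such as a convex body in an ideal gas \cite{dgl} or a small body among dilute hard disks \cite{bgs}. There the limit is an Ornstein--Uhlenbeck process, and the body drives no macroscopic flow.

We derive here the full coupled system. The gas consists of $N$ point particles in a bounded container, which also holds finitely many rigid bodies of macroscopic size and mass. The particles travel on straight lines with speed of order $\ep^{-1}$ and are reflected specularly by the solids. Two particles within distance $\ep$ exchange, at random times, the components of their velocities along the line which joins them. This rule goes back to Morgenstern \cite{mo} and Povzner \cite{po}. Each particle has of order $\ep^{-2}$ such collisions per unit time. Particles collide in the same way with the points of the solids, at a rate multiplied by a factor $\alpha$. Energy is conserved, and so are momentum and angular momentum, except for what is given to the container.

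We prove that, as $\ep\to0$ and $N\ep^{d+2}\to\infty$, the momentum field of the gas and the motion of the bodies converge to the solution of the fluid--rigid body system. The fluid sticks to the solids if $\alpha/\ep\to\infty$, even when $\alpha\to0$. If $\alpha=\beta\ep$, it slips with a friction proportional to $\beta$. The viscosity and the friction are explicit, and the solution need not be small.

The result has three limitations. The collisions are random. Their range is mesoscopic, since the number $N\ep^d$ of neighbors of a particle diverges. Finally, the limit has to be smooth and free of contacts.

We use Yau's relative entropy method \cite{y}. As in \cite{bl}, the mesoscopic range makes the static fluctuations small compared with the entropy of the flow, so that quadratic errors are absorbed by the entropy and no non-gradient analysis is needed. The solids raise two further difficulties. The first is that the gas and the limiting fluid occupy different domains. We transport the limiting flow to the random domain of the gas by a change of variables familiar from uniqueness proofs \cite{iw,gs,cnm}. The resulting local Gibbs state is exactly invariant under reflections, so no boundary flux has to be estimated. The second is that a force of order $\ep^{-1}$ acts on the gas in a layer of width $\ep$ around the solids. We write the unwanted part of this force as a pressure plus a current of small dissipation. This is the step which uses the boundary condition.

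Section \ref{s2} contains the model and the results. In Section \ref{s3} we prove the main theorem, assuming a weak form of Newton's law of viscosity. This law is established in Sections \ref{s4} and \ref{s5}. The static estimates used along the way are proved in Section \ref{s6}.

\section{Notation and Results}
\label{s2}

Fix $d\in\{2,3\}$, a smooth bounded domain $\Omega\subset\R^d$, and finitely many rigid bodies. Each body is the closure of a smooth bounded domain and carries a bounded positive mass density. A position $X$ of the bodies is a tuple of direct isometries, regarded as a point of a Euclidean space of matrices. It is admissible if the bodies are disjoint and contained in $\Omega$. Let $\mc F=\mc F(X)$ be the part of $\Omega$ outside the bodies, and let $\Sigma=\R^d\setminus\mc F$. We choose units in which $\mc F$ has volume $1$. We write $r(x)$ for the distance from $x$ to $\Sigma$, and $n$ for the unit normal to $\partial\mc F$ pointing \emph{into} $\mc F$.

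A velocity $V$ of the bodies is a tangent vector at $X$. We identify it with a vector field on $\Sigma$, which is rigid on each body and vanishes outside $\Omega$. The particles have mass $1/N$, positions $q_i\in\mc F(X)$ and velocities $v_i$. For $\mb v=(V,v_1,\dots,v_N)$, the kinetic metric is
\[
\la\mb v,\mb v'\ra=\int V\cdot V'\,d\mf m+\frac1N\sum_i v_i\cdot v_i',
\]
where $\mf m$ is the mass distribution of the bodies. We set $|V|^2=\int V\cdot V\,d\mf m$.

The deterministic part of the dynamics is a billiard. Bodies and particles move freely. When a particle reaches $\partial\mc F$, the vector $\mb v$ is replaced by its orthogonal reflection, for the kinetic metric, in the hyperplane $(v_i-V(q_i))\cdot n=0$. To avoid modeling contacts between solids, we confine $X$, also by specular reflection, to a smooth relatively compact open set $\mc X$ of admissible positions. We shall see that $\partial\mc X$ is reached with vanishing probability. A billiard in a compact Riemannian manifold with piecewise smooth boundary preserves the Liouville measure, and almost every orbit is defined for all times, with finitely many reflections in bounded intervals \cite[Chapter 6]{cfs}. Let $\mc L^{f}$ be the derivative along the free motion.

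We next define the random part. A collision $c$ is either a pair $\{i,j\}$ or a couple $(i,y)$ with $y\in\Sigma$. Let $e$ be the unit vector in the direction of $q_i-q_j$, respectively $q_i-y$, and set
\[
\ell_c(\mb v)=(v_i-v_j)\cdot e,\qquad\text{respectively}\qquad
\ell_c(\mb v)=(v_i-V(y))\cdot e.
\]
The collision keeps the positions and replaces $\mb v$ by its orthogonal reflection $\mb v^c$ in the kernel of $\ell_c$. This is the elastic collision with impulse parallel to $e$. It satisfies
\begin{equation}\label{refl}
\la\mb v^c-\mb v,\mb v'\ra=-\frac{m_c}{N}\,\ell_c(\mb v)\,\ell_c(\mb v'),
\end{equation}
where $m_c=1$ for a pair, and $m_c=2+O(1/N)$ is a function of $(X,q_i,y)$ for $c=(i,y)$.

Let $k$ be the uniform probability density on the unit ball, and $k_\ep(x)=\ep^{-d}k(x/\ep)$. For $\alpha\ge0$ define a measure $\pi$ on collisions, depending on the positions, by
\[
\int F\,d\pi=\frac1{N^2}\sum_{i<j}k_\ep(q_i-q_j)F(\{i,j\})
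+\frac\alpha N\sum_i\int_\Sigma k_\ep(q_i-y)F(i,y)\,dy.
\]
Fix $\lambda>0$. The process is the billiard interrupted by jumps with generator
\[
\mc L^{c}f=\frac{\lambda N}{\ep^2}\int (f^c-f)\,d\pi(c),
\]
where $f^c$ is the value of $f$ after the collision $c$. For fixed $N$ and $\ep$ the jump rate is bounded. Dynkin's formula holds with $\mc L=\mc L^f+\mc L^c$ for $C^1$ functions which are invariant under the reflections of the billiard and which, with their derivatives, grow polynomially in $\mb v$.

\subsection{The invariant state}
Let
\[
\theta=\frac1{N\ep^2},\qquad \gamma=\frac1{N\ep^{d+2}}.
\]
We always assume that $\gamma\le1$. Let $G$ be the Gibbs measure at temperature $\theta$. Under $G$, the position $X$ is uniform in $\mc X$, the $q_i$ are independent and uniform in $\mc F(X)$ given $X$, and $\mb v$ has density proportional to $\exp\{-\la\mb v,\mb v\ra/2\theta\}$. In particular, the vectors $\xi_i=\ep v_i$ are standard Gaussian. The billiard preserves $G$, and $\mc L^c$ is symmetric in $L^2(G)$.

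\subsection{Incompressible limit}
We consider two regimes:
\begin{itemize}
\item[(a)] $\ep\le\alpha\le1$;
\item[(b)] $\alpha=\beta\ep$ for a fixed $\beta\ge0$.
\end{itemize}
The viscosity $\nu=\nu_c+\nu_k$ and, in regime (b), the friction $b$ are given by
\[
\nu_c=\frac{\lambda}{2(d+2)^2},\qquad \nu_k=\frac{d+2}{2\lambda},\qquad
b=2\lambda\beta\int k(z)\,z_d^+\,\frac{z_1^2}{|z|^2}\,dz.
\]
In regime (a) we set $b=0$ for notational convenience. The part $\nu_c$ accounts for the momentum transferred at a distance by collisions, and $\nu_k$ for the momentum carried by the particles. Such a splitting is classical in formal kinetic theory; see for instance \cite{mbe}.

These constants will appear through the following identities. Write $e=z/|z|$, and let ${}^\perp$ denote the component orthogonal to $e$. For a symmetric traceless matrix $B$ and a vector $w$ orthogonal to $n$,
\begin{equation}\label{const}
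\begin{gathered}
\lambda\int k\,|z|^2(e\cdot Be)\,e\otimes e\,dz=4\nu_cB,\qquad
2\lambda\int k\,(Be)^\perp\otimes e\,dz=\frac{B}{\nu_k},\\
2\lambda\beta\int k\,(z\cdot n)^+(w\cdot e)\,e\,dz=b\,w.
\end{gathered}
\end{equation}

The unknowns of the limiting system are the position $X^*_t$ of the bodies, with velocity $V^*_t$, and the velocity $u$ and pressure $p$ of the fluid. With $\sigma=\nu(\nabla u+\nabla u^{T})-pI$, the equations are
\begin{equation}\label{ns}
\left\{
\begin{aligned}
&\partial_tu+u\cdot\nabla u=\dv\sigma,\quad \dv u=0 &&\text{in }\mc F(X^*_t),\\
&\int(\partial_tV^*+V^*\cdot\nabla V^*)\cdot W\,d\mf m=\int_{\partial\mc F}W\cdot\sigma n &&\text{for all }W,
\end{aligned}\right.
\end{equation}
where $W$ runs over the velocities of the bodies. The second line is the balance of momentum and angular momentum for each body. On $\partial\mc F(X^*_t)$ we require
\begin{equation}\label{bc}
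\begin{aligned}
&u=V^* &&\text{in regime (a)},\\
&(u-V^*)\cdot n=0,\quad (\sigma n)_{\tan}=b\,(u-V^*) &&\text{in regime (b)}.
\end{aligned}
\end{equation}
We refer to \cite{t,agmn,mnr} for existence and regularity results. From now on we fix a solution on $[0,T]$ which is smooth up to the boundary, and a set $\mc X$ which contains its trajectory. We extend $u$ and $p$ smoothly to $\R^d$.

\subsection{Local Gibbs states}
For $X$ close to $X_t^*$ there is a volume preserving diffeomorphism $\Theta_{t,X}$ of $\R^d$ with the following properties. It is smooth in $(t,X)$. It is the identity when $X=X^*_t$, and it is always the identity near $\R^d\setminus\Omega$. Near each body it is the isometry which takes that body from its place in $X^*_t$ to its place in $X$. To construct it, write each of these isometries as the time one flow of a small rigid field, multiply a stream function or vector potential of this field by a cutoff around the body, and take the time one flow of the sum of the curls.

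Let $\omega(t,X)$ be a smooth cutoff, equal to $1$ near $X^*_t$ and supported in a small neighborhood of $X_t^*$ inside $\mc X$. Define
\[
U=\omega\,\Theta_*u,\qquad U^S=\omega\,\Theta_*V^*,\qquad P=\omega\,p\circ\Theta^{-1},
\]
where $\Theta_*$ is the push-forward of vector fields. Let $D=(\nabla U+\nabla U^T)/2$, and write $[U]=U-U^S$ on $\partial\mc F$. For \emph{every} $(t,X)$, the field $U^S$ is a velocity of the bodies, $D$ is traceless in $\mc F(X)$, and on $\partial\mc F(X)$
\begin{equation}\label{bcU}
[U]=0\ \text{ in regime (a)},\qquad
[U]\cdot n=0,\ \ 2\nu(Dn)_{\tan}=b[U]\ \text{ in regime (b)}.
\end{equation}
Indeed, the conditions \eqref{bc} are linear and invariant under isometries.

Let $\mb U=(U^S,U(q_1),\dots,U(q_N))$. The local Gibbs state is
\[
G_t=e^{\Psi/\theta}\,G,\qquad \Psi=\la\mb v,\mb U\ra-\tfrac12\la\mb U,\mb U\ra.
\]
It is the image of $G$ under the translation of the velocities by $\mb U$.

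\subsection{Statement of the result}
Let $\mu_t$ be the law of the process at time $t$, let $H$ denote relative entropy, and set
\[
\mc H(t)=\theta H(\mu_t|G_t),\qquad
\mc E(t)=\mc H(t)+\int|X-X^*_t|^2\,d\mu_t.
\]
With this normalization, a change of order one in the velocity field has entropy of order one. Let
\[
\kappa=\ep^{1/4}+\gamma+(\ep/\alpha)^{1/2}\ \text{ in regime (a)},\qquad
\kappa=\ep^{1/4}+\gamma\ \text{ in regime (b)}.
\]

\begin{theorem}\label{main}
Fix a smooth solution of \eqref{ns}, \eqref{bc} on $[0,T]$ as above, and a constant $C_0$. There exist $\ep_0>0$ and $C<\infty$, independent of $N$, $\ep$ and, in regime (a), of $\alpha$, with the following property. If $\ep\le\ep_0$ and
\begin{equation}\label{L2}
\|d\mu_0/dG\|_{L^2(G)}\le e^{C_0/\theta},
\end{equation}
then $\mc E(t)\le C\{\mc E(0)+\kappa\}$ for $0\le t\le T$.
\end{theorem}

For example, let $X$ be uniform in the ball of radius $\ep$ around $X^*_0$, and let the $q_i$ be independent and uniform in $\mc F(X)$. Let $V$ and the $v_i$ be Gaussian with the same covariance as under $G$ and with means $V^*_0$ and $u(0,q_i)$. Then \eqref{L2} holds and $\mc E(0)\le C\ep$.

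\begin{corollary}\label{cor}
Under the same assumptions, for $0\le t\le T$ and every continuous $\varphi:\R^d\to\R^d$ bounded by $1$, the expectations of
\[
\sup_{s\le T}|X_s-X^*_s|^2,\qquad |V_t-V^*_t|^2,\qquad
\Big|\frac1N\sum_iv_i(t)\cdot\varphi(q_i(t))-\int_{\mc F(X_t^*)}u(t)\cdot\varphi\Big|^2
\]
are bounded by $C\{\mc E(0)+\kappa\}$. So is the probability that $X$ reaches $\partial\mc X$ before time $T$.
\end{corollary}

\section{Proof of the incompressible limit}
\label{s3}

From now on $\E$ is the expectation with respect to $\mu_t$, and $E_\xi$ is integration over standard Gaussian vectors. All fields may depend on $(t,X)$, and this dependence is omitted. In integrals against $k_\ep(x-y)$ we write $z=(x-y)/\ep$ and $e=z/|z|$. Let
\[
\mb w=\mb v-\mb U=(W,w_1,\dots,w_N),\quad \eta_i=\ep w_i,\quad
K=\log(1/\ep),\quad \delta=\ep^{1/2}.
\]
Note that $\theta\le\ep^2$, that $\delta+\ep K^6\le C\kappa^2$, and that $\delta K^4\le C\kappa$. For two functions of time and of the state, $R\approx R'$ means that
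\[
\Big|\int_0^t\E[R-R']\,ds\Big|\le C\int_0^t\mc E(s)\,ds+C\kappa
\qquad\text{for all }t\le T.
\]

We shall use one geometric fact. If $x\in\mc F$ and $r(x)\le\ep$, let $\bar x$ be the nearest point of $\partial\mc F$. Within the unit ball, the sets $\{z:x-\ep z\in\Sigma\}$ and $\{z:z\cdot n(\bar x)>r(x)/\ep\}$ differ by a set of volume $O(\ep)$. Hence, for bounded $h$,
\begin{equation}\label{flat}
\frac1\ep\int_{\mc F}\int_\Sigma k_\ep(x-y)h(\bar x,z)\,dy\,dx
=\int_{\partial\mc F}\int k(z)(z\cdot n)^+h(\bar x,z)\,dz\,d\bar x+O(\ep).
\end{equation}

\subsection{Entropy, Dirichlet form and static estimates}
Let $f_t=d\mu_t/dG$ and
\[
\mc D(t)=2\lambda\ep^{-4}\iint\big(\sqrt{f_t^c}-\sqrt{f_t}\big)^2\,d\pi\,dG.
\]
Since $G$ is invariant, \eqref{L2} holds at all times. Moreover,
\begin{equation}\label{ent}
\theta H(\mu_t|G)+\int_0^t\mc D(s)\,ds\le\theta H(\mu_0|G)\le 2C_0.
\end{equation}
To see this, suppose first that $f_0$ lies between two positive constants, and differentiate $f_t\log f_t$ along the billiard flow, which preserves $G$. The derivative of the entropy is $\int(\mc L^cf_t)\log f_t\,dG$, and $(x-y)(\log x-\log y)\ge4(\sqrt x-\sqrt y)^2$. The general case follows by approximation in $L^2(G)$. The last bound in \eqref{ent} is Jensen's inequality. By the entropy inequality $|\E\Psi|\le C$, so that $\mc E(t)\le C$.

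A function $F$ of a collision $c$ and of the state is called \emph{odd} if it changes sign when $c$ is performed. Set
\[
Q(F)=\lambda\ep^{-2}\int F\,d\pi,\qquad \|F\|^2=\lambda\int F^2\,d\pi.
\]
If $F$ is odd, then $\E Q(F)=\frac\lambda2\ep^{-2}\iint F(f_t-f_t^c)\,d\pi\,dG$. Factor $f_t-f_t^c$ as a difference of squares and use $xy/2\le2x^2+y^2/32$. This gives
\begin{equation}\label{var}
s\,\E Q(F)\le\mc D(t)+\frac{s^2}8\,\E\|F\|^2,\qquad s\in\R.
\end{equation}
Taking $s=\pm1/\kappa$ and using \eqref{ent}, we find that
\begin{equation}\label{small}
F\text{ odd and }\E\|F\|^2\le C\kappa^2\quad\Longrightarrow\quad Q(F)\approx0.
\end{equation}

Let $\rho_i=N^{-1}\sum_{j\ne i}k_\ep(q_i-q_j)$. Particle $i$ is \emph{good} if $\rho_i\le2$, and \emph{bad} otherwise. A pair $\{i,j\}$ is \emph{regular} if both particles are good and $|\xi_i|^2+|\xi_j|^2\le K^2$. This property is preserved by the collision $\{i,j\}$. Set $k_{ii}=0$ and
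\[
k_{ij}=N^{-1}k_\ep(q_i-q_j)\mb 1\{i,j\text{ good}\},\qquad
\mc T=\theta\sum_i(1+|\xi_i|^2)\mb 1\{|\xi_i|>K/2\}.
\]
Thus $\sum_jk_{ij}\le2$. For a function $h(x,y)$ let
\[
\Delta_i(h)=\sum_jk_{ij}h(q_i,q_j)-\int_{\mc F}k_\ep(q_i-y)h(q_i,y)\,dy.
\]
The next three lemmas are proved in Section \ref{s6}.

\begin{lemma}\label{one}
Suppose that $|h(x,\xi)|\le A/\ep$ and $\int_{\mc F}E_\xi h^2\,dx\le A^2$ for all $X$. Then
\[
\E\Big[\Big(\frac1N\sum_ih(q_i,\xi_i)-\int_{\mc F}E_\xi h\,dx\Big)^2\Big]\le C\ep^2A^2.
\]
Moreover, $\E[|W|^2+\mc T]\le C(\mc H+\ep)$ and, for $l\ge\ep$,
\begin{equation}\label{layer}
\E\Big[\frac1N\sum_i(1+|\xi_i|^2)\mb 1\{r(q_i)\le l\}\Big]\le Cl.
\end{equation}
\end{lemma}

\begin{lemma}\label{two}
\begin{itemize}
\item[(i)] If $|h(x,y)|\le1$, then $\theta\,\E\sum_i|\Delta_i(h)|^2\le C(\mc H+\gamma+\ep)$.
\item[(ii)] The integral of $1+|\xi_i|^2+|\xi_j|^2$ with respect to $\pi$ over the irregular pairs has expectation at most $C\ep K^2$.
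\item[(iii)] If $h(x,\xi,y,\xi')$ is symmetric in the two particles and $|h|\le(1+|\xi|+|\xi'|)^4$, then
\[
\E\Big|\int_{\rm regular}h\,d\pi-\frac12\int_{\mc F}\int_{\mc F}k_\ep(x-y)E_\xi h\,dy\,dx\Big|\le C\ep K^6.
\]
\end{itemize}
\end{lemma}

\begin{lemma}\label{gauss}
Let $c_i$ be vectors depending on the positions and on $V$. Let $M_{ij}$, $M_i$ be matrices of norm at most $1$ depending on the positions, with $M_i$ traceless. Then
\begin{align}
\Big|\theta\,\E\sum_ic_i\cdot\eta_i\Big|&\le C\mc H+C\theta\,\E\sum_i|c_i|^2,\label{g1}\\
\Big|\theta\,\E\sum_{i,j}k_{ij}\,\eta_i\cdot M_{ij}\eta_j\Big|&\le C(\mc H+\gamma),\label{g2}\\
\Big|\theta\,\E\sum_i\eta_i\cdot M_i\eta_i\Big|&\le C\mc H+C\theta\,\E\sum_i|M_i|^2.\label{g3}
\end{align}
If $Y$ is a vector valued function with $|Y|\le1$ and $E_\xi Y=0$, then \eqref{g1} and \eqref{g2} also hold with $Y(\xi_i)$ in place of $\eta_i$ and $1$ in place of $\mc H$.
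\end{lemma}

In particular $\E|V|^2\le C$ and, by \eqref{g1} and Lemma \ref{one},
\begin{equation}\label{lin}
\frac1N\sum_iw_i\cdot c_i\approx0\quad\text{if}\quad
|c_i|\le C\big(\ep+\mb 1\{r(q_i)\le3\delta\}+|X-X^*_t|+|W|\big).
\end{equation}

\subsection{The relative entropy method}
By Gronwall's lemma, Theorem \ref{main} reduces to the following bound.

\begin{proposition}\label{gron}
For $t\le T$, $\ \mc E(t)\le\mc E(0)+C\int_0^t\mc E(s)\,ds+C\kappa$.
\end{proposition}

We first show that a pressure does no work. For a scalar field $R$ let
\[
\Pi(R)=\frac1N\sum_iw_i\cdot\nabla R(q_i)+\int_{\partial\mc F}R\,W\cdot n.
\]

\begin{lemma}\label{press}
Let $R$ be of class $C^1$ in $(t,X,x)$, with $|R|\le C$ and with first derivatives bounded by $C(1+\ep^{-1}\mb 1\{r(x)\le\ep\})$. Then $\Pi(R)\approx0$.
\end{lemma}

\begin{proof}
Let $Z=N^{-1}\sum_iR(q_i)-\int_{\mc F}R$ and $h=\partial_tR+\partial_XR[V]+U\cdot\nabla R$. Since $\int_{\mc F}U\cdot\nabla R=-\int_{\partial\mc F}R\,U^S\cdot n$, the transport formula gives
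\[
(\partial_t+\mc L)Z=\Pi(R)+\Big\{\frac1N\sum_ih(q_i)-\int_{\mc F}h\Big\}.
\]
The function $h$ is affine in $V$. Apply Lemma \ref{one} with $A=C\ep^{-1/2}$ to its coefficients. By Schwarz's inequality, the braces have $L^1$ norm $O(\ep^{1/2})$. The same lemma gives $\E|Z|\le C\ep$, and Dynkin's formula finishes the proof.
\end{proof}

The function $\Psi$ is invariant under the reflections of the billiard, because $[U]\cdot n=0$ and $\mb U$ vanishes near $\partial\mc X$. Since $\mc H=\theta H(\mu_t|G)-\E\Psi$, we obtain from \eqref{ent} that
\begin{equation}\label{prod}
\mc H(t)-\mc H(0)\le-\int_0^t\big\{\mc D(s)+\E(\partial_s+\mc L)\Psi\big\}\,ds.
\end{equation}

We compute the collision term first. Let $J(x,y)$ be defined for $x\in\mc F$ and $|x-y|\le\ep$, and be symmetric on $\mc F\times\mc F$. Associate with it the odd function
\[
F^J(\{i,j\})=\ep J(q_i,q_j)\,\ell_c(\mb v),\qquad
F^J(i,y)=\alpha^{-1}\ep J(q_i,y)\,\ell_c(\mb v).
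\]
If $\alpha=0$, the second formula is dropped, and $F^J$ is used only for $J$ vanishing on $\mc F\times\Sigma$. By \eqref{refl}, $-\mc L^c\Psi$ equals $\mc C:=Q(F^{J_0})$, where
\[
J_0(x,y)=\begin{cases}
\ep^{-1}(U(x)-U(y))\cdot e,& y\in\mc F,\\
\alpha\,m_c\,\ep^{-1}(U(x)-U^S(y))\cdot e,& y\in\Sigma.
\end{cases}
\]
This function is bounded. More precisely, by \eqref{bcU},
\begin{equation}\label{J0}
J_0=\begin{cases}
|z|\,e\cdot D(x)e+O(\ep),& y\in\mc F,\\
O(\alpha),& y\in\Sigma,\text{ regime (a)},\\
2\beta\,[U](\bar x)\cdot e+O(\ep),& y\in\Sigma,\text{ regime (b)}.
\end{cases}
\end{equation}

We turn to the free motion. Let $a=\partial_tU+\partial_XU[U^S]+U\cdot\nabla U$, and let $a^S=\partial_tU^S+\partial_XU^S[U^S]+U^S\cdot\nabla U^S$. The acceleration of a free rigid body is orthogonal in $L^2(\mf m)$ to rigid fields. Therefore
\begin{align*}
(\partial_t+\mc L^f)\Psi={}&\frac1N\sum_iw_i\cdot\big\{a+\partial_XU[W]+Dw_i\big\}(q_i)\\
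&+\int W\cdot a^S\,d\mf m+O(|W|^2).
\end{align*}
At $X=X^*_t$, the fields $a$ and $a^S$ are the accelerations which appear in \eqref{ns}. By smoothness, with $\sigma_U=2\nu D-PI$,
\begin{gather*}
a=\dv\sigma_U+O(|X-X_t^*|)\quad\text{in }\mc F(X),\\
\int W\cdot a^S\,d\mf m=\int_{\partial\mc F}W\cdot\sigma_Un+O(|W|\,|X-X^*_t|).
\end{gather*}
We discard the errors by \eqref{lin} and Lemma \ref{one}, and the pressure by Lemma \ref{press}. The result is
\begin{equation}\label{CKR}
-(\partial_t+\mc L)\Psi\approx\mc C+\mc K-\mc R,
\end{equation}
where
\[
\mc K=-\frac1N\sum_iw_i\cdot D(q_i)w_i,\qquad
\mc R=\frac{2\nu}N\sum_iw_i\cdot\dv D(q_i)+2\nu\int_{\partial\mc F}W\cdot Dn.
\]

The sum $\mc C+\mc K$ is the microscopic stress tested against $\mb U$. We compare it in two ways with the macroscopic dissipation
\[
\Xi=2\nu\int_{\mc F}|D|^2+b\int_{\partial\mc F}|[U]|^2.
\]
The first comparison plays the role of the sharp dissipation bound of \cite{bgl} for the Boltzmann equation. The second is a weak form of Newton's law of viscosity and of the boundary condition.

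\begin{lemma}\label{diss}
There is an odd function $F$ such that $Q(F)\approx\mc C+\mc K$ and $\E\|F\|^2\le2\,\E\Xi+C\kappa$.
\end{lemma}

\begin{lemma}\label{newton}
$\mc C+\mc K+\mc R\approx\Xi$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{gron}]
By \eqref{CKR} and the two lemmas, $-(\partial_t+\mc L)\Psi\approx2Q(F)-\Xi$. By \eqref{var} with $s=2$, the right hand side has expectation at most $\mc D(t)+C\kappa$. The Dirichlet form thus cancels in \eqref{prod}, and $\mc H(t)\le\mc H(0)+C\int_0^t\mc E+C\kappa$. On the other hand, $X$ has velocity $U^S+W$, and $U^S$ is smooth and equals $V^*_t$ at $X_t^*$. Hence
\begin{equation}\label{dX}
\Big|\frac d{dt}|X-X^*_t|^2\Big|\le C\big(|X-X^*_t|^2+|W|^2\big).
\end{equation}
It remains to recall that $\E|W|^2\le C(\mc H+\ep)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The claims on $X$ and $V$ follow from \eqref{dX}, Lemma \ref{one} and the theorem. Under $G_t$, given the positions, $Y=N^{-1}\sum_iw_i\cdot\varphi(q_i)$ is a centered Gaussian variable of variance at most $\theta$. The entropy inequality gives $\E Y^2\le C(\mc H+\theta)$. By Lemma \ref{one}, $N^{-1}\sum_i(U\cdot\varphi)(q_i)$ is within $C\ep$ of $\int_{\mc F(X)}U\cdot\varphi$ in $L^2$. This integral differs from $\int_{\mc F(X^*_t)}u\cdot\varphi$ by $O(|X-X^*_t|)$.
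\end{proof}

\subsection{One block estimates}
We now replace sums over collisions by sums over particles, first for currents which are linear in the velocities. Let
\begin{align*}
\mf f_J(x)&=\frac\lambda\ep\int_{\R^d}k_\ep(x-y)J(x,y)\,e\,dy,\\
\Lambda(J)&=\frac1N\sum_iw_i\cdot\mf f_J(q_i)-\frac\lambda\ep\int_{\mc F}\int_\Sigma k_\ep J\,W(y)\cdot e\,dy\,dx,\\
I(J)&=\frac\lambda2\int_{\mc F}\int_{\mc F}k_\ep JJ_0\,dy\,dx
+\frac\lambda\ep\int_{\mc F}\int_\Sigma k_\ep J\,(U(x)-U^S(y))\cdot e\,dy\,dx.
\end{align*}

\begin{lemma}\label{lemJ}
If $|J|\le C$, then $Q(F^J)\approx\Lambda(J)+I(J)$. If in addition $J$ vanishes on $\mc F\times\Sigma$ and $|J|\le C(\ep+\mb 1\{r(x)\le3\delta\})$, then $\Lambda(J)\approx0$.
\end{lemma}

\begin{proof}
By Lemma \ref{two}(ii) and \eqref{small}, we may remove the pairs which contain a bad particle. Write $\ell_c(\mb v)=\ell_c(\mb w)+\ell_c(\mb U)$. For the remaining pairs, $\ell_c(\mb w)$ contributes
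\[
\frac\lambda{\ep N}\sum_iw_i\cdot\int_{\mc F}k_\ep(q_i-y)J(q_i,y)\,e\,dy
+\lambda\theta\sum_i\eta_i\cdot\Delta_i(Je).
\]
The second sum is $\approx0$ by \eqref{g1} and Lemma \ref{two}(i). By parts (ii) and (iii) of that lemma, $\ell_c(\mb U)$ contributes the first term of $I(J)$, up to $O(\ep K^6)$ in $L^1$. The collisions with the solids contribute
\[
\frac\lambda{\ep N}\sum_i\int_\Sigma k_\ep(q_i-y)J(q_i,y)\,\big\{w_i-W(y)+U(q_i)-U^S(y)\big\}\cdot e\,dy.
\]
In the terms without $w_i$, we replace the sum by an integral, using Lemma \ref{one} with $A=C\ep^{-1/2}$ and expanding $W$ in a basis. The error is $O(\ep^{1/2})$ in $L^1$. This proves the first claim.

Under the additional assumptions, $|I(J)|\le C\delta$, and $\E\|F^J\|^2\le C(\delta+\ep K^6)$ by Lemma \ref{two}. The second claim follows from \eqref{small}.
\end{proof}

Next, let $B(x)$ be a field of symmetric traceless matrices. For regular pairs set
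\[
F^B(\{i,j\})=2\,\big[(\xi_i-\xi_j)\cdot e\big]\,\big\{\eta_i^\perp\cdot B(q_i)e-\eta_j^\perp\cdot B(q_j)e\big\},
\]
and let $F^B=0$ for all other collisions. This function is odd, since a collision does not change the components orthogonal to $e$. Define an operator on symmetric traceless matrices by
\[
\mc A_xB=2\lambda\int_{\mc F}k_\ep(x-y)\operatorname{sym}\big((Be)^\perp\otimes e\big)\,dy.
\]
By \eqref{const}, $\mc A_xB=B/\nu_k$ if $r(x)\ge\ep$. At any $x\in\mc F$, the domain of integration contains a half ball, up to a relative volume $O(\ep)$. Since $|(Be)^\perp|^2$ is even in $e$, we get $B:\mc A_xB\ge(1/(2\nu_k)-C\ep)|B|^2$. Thus $\mc A_x^{-1}$ is bounded up to the boundary.

\begin{lemma}\label{lemB}
If $|B|\le C$, then $Q(F^B)\approx N^{-1}\sum_iw_i\cdot\big(\mc A_{q_i}B(q_i)\big)w_i$.
\end{lemma}

\begin{proof}
Removing the restriction $|\xi_i|^2+|\xi_j|^2\le K^2$ changes $Q(F^B)$ by at most $C\mc T$, and $\mc T\approx0$. Since $(\xi_i-\xi_j)\cdot e=(\eta_i-\eta_j)\cdot e+\ep^2J_0$, we are left with
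\[
2\lambda\theta\sum_{i,j}k_{ij}\,\big\{\eta_i\cdot e-\eta_j\cdot e+\ep^2J_0(q_i,q_j)\big\}\;\eta_i^\perp\cdot B(q_i)e.
\]
The second term in the braces is handled by \eqref{g2}, and the third by \eqref{lin}. The first gives the required expression plus $\theta\sum_i\eta_i\cdot\Delta_i(h)\eta_i$, where $h=2\lambda(B(x)e)^\perp\otimes e$. The matrices $\Delta_i(h)$ are bounded and traceless, so \eqref{g3} and Lemma \ref{two}(i) apply.
\end{proof}

In particular,
\begin{equation}\label{B0}
\mc K\approx Q(F^{B_0}),\qquad B_0(x)=-\mc A_x^{-1}D(x),
\end{equation}
and $B_0=-\nu_kD$ wherever $r\ge\ep$.

\begin{proof}[Proof of Lemma \ref{diss}]
Let $F$ be $F^{J_0}+F^{B_0}$ on regular pairs, $0$ on irregular pairs, and $F^{J_0}$ on collisions with the solids. Then $Q(F)\approx\mc C+\mc K$ by \eqref{B0}, Lemma \ref{two}(ii) and \eqref{small}.

For standard Gaussian vectors, $(\xi-\xi')\cdot e$ has variance $2$ and is independent of the components orthogonal to $e$. By Lemma \ref{two}(iii), \eqref{J0} and \eqref{const}, the pairs contribute to $\|F\|^2$
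\[
\lambda\int_{\mc F}\int k(z)\big\{|z|^2(e\cdot De)^2+8\nu_k^2|(De)^\perp|^2\big\}\,dz\,dx
=4\nu\int_{\mc F}|D|^2,
\]
up to $O(\ep K^6)$ in $L^1$.

If $\alpha>0$, the solids contribute
\[
\frac\lambda N\sum_i\int_\Sigma k_\ep(q_i-y)\,\alpha^{-1}J_0^2\,\big((\xi_i-\ep V(y))\cdot e\big)^2\,dy.
\]
Here $\alpha^{-1}J_0^2\le C/\ep$, and only particles with $r(q_i)\le\ep$ appear. By \eqref{layer} and Schwarz's inequality, dropping $\ep V$ costs $O(\ep^{1/2})$ in $L^1$. Dropping the particles with $|\xi_i|>K$ costs $C\ep\mc T$. Lemma \ref{one} with $A=CK^2\ep^{-1/2}$ then replaces the sum by $\lambda\alpha^{-1}\int_{\mc F}\int_\Sigma k_\ep J_0^2$, with an error $O(K^2\ep^{1/2})$. By \eqref{J0}, \eqref{flat} and \eqref{const}, this integral equals $2b\int_{\partial\mc F}|[U]|^2+O(\ep)$ in both regimes.
\end{proof}

\section{The viscous stress}
\label{s4}

This section proves Lemma \ref{newton}, except for one boundary term. Fix a smooth $\chi_0:\R\to[0,1]$ which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Set
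\[
\chi(x)=\chi_0(r(x)/\delta),\qquad \zeta(\xi)=1-\chi_0(|\xi|/K).
\]
The derivatives of $\chi$ of order $l$ in $(X,x)$ are $O(\delta^{-l})$. We start with the kinetic part of the stress, for which we use a corrector of Chapman--Enskog type.

\begin{lemma}\label{kin}
$\mc K\approx-2\nu_kN^{-1}\sum_iv_i\cdot\dv(\chi D)(q_i)$.
\end{lemma}

\begin{proof}
Let $B=-\nu_k\chi D$. It agrees with $B_0$ where $r\ge2\delta$. By Lemma \ref{two}(iii), \eqref{small} and \eqref{B0}, we have $\mc K\approx Q(F^B)$. Consider
\[
\Phi=\frac1N\sum_i\zeta(\xi_i)\,\xi_i\cdot B(q_i)\xi_i.
\]
Since $B$ vanishes where $r\le\delta$, neither the reflections nor the collisions with the solids change $\Phi$. Each summand has Gaussian mean zero, so $\E|\Phi|\le C\ep$ by Lemma \ref{one}. Hence $(\partial_t+\mc L)\Phi\approx0$.

We have $\mc L^c\Phi=Q(F)$, where $F=N(\Phi^c-\Phi)$ is odd and bounded by $CK^2$. For a regular pair the cutoffs equal $1$ before and after the collision, and $B(q_i)-B(q_j)=O(\delta)$. Therefore
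\[
F=-2\big[(\xi_i-\xi_j)\cdot e\big](\xi_i-\xi_j)^\perp\cdot B(q_i)e+O(\delta K^2)
=-F^B+O(\delta K^2).
\]
Together with Lemma \ref{two}(ii), this gives $\E\|F+F^B\|^2\le C\ep K^6$. Thus $\mc L^c\Phi\approx-\mc K$, and
\[
\mc K\approx(\partial_t+\mc L^f)\Phi
=\frac1N\sum_i\zeta(\xi_i)\,\xi_i\cdot\big\{\partial_tB+\partial_XB[V]+\ep^{-1}(\xi_i\cdot\nabla)B\big\}(q_i)\,\xi_i.
\]
The first two matrices in the braces are traceless. By Lemma \ref{one} with $A=C/\delta$, their contribution is $O(\delta)$ in $L^1$. For the third one, write
\[
\sum_{l,m,s}\xi^{l}\xi^{m}\xi^{s}\,\partial_sB_{lm}(x)=2\,\xi\cdot\dv B(x)+\ep^{-1}\mf p_x(\xi),
\]
where superscripts denote coordinates. Since $B$ is traceless, $\mf p_x$ is a Hermite polynomial of degree three. Its coefficients are $O(\delta)$. Its contribution, $\theta\sum_i\zeta(\xi_i)\mf p_{q_i}(\xi_i)$, is $\approx0$ by Lemma \ref{cubic} below. In the linear term we remove $\zeta$ at a cost $C\mc T$, and obtain $2N^{-1}\sum_iv_i\cdot\dv B(q_i)$.
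\end{proof}

\begin{proof}[Proof of Lemma \ref{newton}]
By Lemma \ref{lemJ}, $\mc C\approx\Lambda(J_0)+I(J_0)$. By \eqref{J0}, \eqref{flat} and \eqref{const},
\[
I(J_0)=2\nu_c\int_{\mc F}|D|^2+b\int_{\partial\mc F}|[U]|^2+O(\ep).
\]
In Lemma \ref{kin} write $v_i=w_i+U(q_i)$. By Lemma \ref{one} and an integration by parts, the terms containing $U(q_i)$ sum to $2\nu_k\int_{\mc F}|D|^2$, up to $O(\delta)$ in $L^1$. Hence
\begin{equation}\label{e1}
\mc C+\mc K-\Xi\approx\Lambda(J_0)-\frac{2\nu_k}N\sum_iw_i\cdot\dv(\chi D)(q_i).
\end{equation}

We now represent $\mc R$ by a current. The field $\tilde D=\nu_c^{-1}(\nu-\nu_k\chi)D$ is defined on all of $\R^d$. For $y$ in either $\mc F$ or $\Sigma$, let
\[
J_1(x,y)=|z|\;e\cdot\tilde D\Big(\frac{x+y}2\Big)e.
\]
Expand $\tilde D$ around $x$ in the definition of $\mf f_{J_1}$. The term of order zero is odd in $z$, and \eqref{const} gives
\[
\mf f_{J_1}=-2\nu_c\dv\tilde D+O(\ep+\mb 1\{r\le3\delta\}).
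\]
By \eqref{flat} and \eqref{const}, the second term of $\Lambda(J_1)$ is $-2\nu\int_{\partial\mc F}W\cdot Dn+O(\ep|W|)$. Here we replaced $(z\cdot n)^+$ by $z\cdot n/2$, which is allowed because the rest of the integrand is odd in $z$. In view of \eqref{lin},
\[
\Lambda(J_1)\approx-\mc R+\frac{2\nu_k}N\sum_iw_i\cdot\dv(\chi D)(q_i).
\]
Combining this with \eqref{e1}, we get $\mc C+\mc K+\mc R-\Xi\approx\Lambda(J_0-J_1)$.

Since $\tilde D=D$ where $r\ge2\delta$, the restriction of $J_0-J_1$ to $\mc F\times\mc F$ satisfies the assumptions of the second part of Lemma \ref{lemJ}. What remains is $\Lambda(J_\Sigma)$, where
\[
J_\Sigma(x,y)=(J_0-J_1)(x,y)\,\mb 1\{y\in\Sigma\}.
\]
This term is $\approx0$ by Proposition \ref{bdry} below.
\end{proof}

We still owe the estimate on cubic polynomials. Let $\mc P$ be the space of Hermite polynomials of degree three on $\R^d$, that is, the cubic polynomials which are orthogonal under $E_\xi$ to all polynomials of lower degree.

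\begin{lemma}\label{cubic}
Let $\mf p_x\in\mc P$ have coefficients $O(\delta)$ and vanish when $r(x)\le\ep$. Then $\theta\sum_i\zeta(\xi_i)\mf p_{q_i}(\xi_i)\approx0$.
\end{lemma}

\begin{proof}
For a unit vector $e$, let $A_e$ be the orthogonal projection of $\mc P$ onto the span of the products of a Hermite polynomial of positive degree in $\xi\cdot e$ and one of positive degree in $\xi^\perp$. The average $\bar A$ of $A_e$ over the sphere is invertible. Indeed, an element of its kernel is annihilated by every $A_e$. The symmetric trilinear form $S$ given by its leading part then satisfies $S(e,e,e')=0$ whenever $e'\perp e$. So $S(e,e,e)$ is constant on the sphere. Being odd, it vanishes, and $S=0$.

Let $\mf q_x=\bar A^{-1}\mf p_x$. On regular pairs define
\[
F=(A_e\mf q_{q_i})(\xi_i)-(A_e\mf q_{q_i})(\xi_i^c)+(A_e\mf q_{q_j})(\xi_j)-(A_e\mf q_{q_j})(\xi_j^c),
\]
and let $F=0$ otherwise. This function is odd and bounded by $C\delta K^3$, so $Q(F)\approx0$.

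We have $\xi_i^c=\xi_i^\perp+(\xi_j\cdot e)e$. By the definition of $A_e$,
\[
(A_e\mf q_{q_i})(\xi_i^c)=Y(\xi_i)\cdot M_{ij}Y(\xi_j),\qquad Y(\xi)=(\xi,\xi\otimes\xi-I),
\]
where $M_{ij}=O(\delta)$ depends only on the positions. Let $\hat Y=\zeta Y-E_\xi[\zeta Y]$, and note that $|E_\xi[\zeta Y]|\le Ce^{-K^2/4}$. Then
\[
Q(F)=\lambda\theta\sum_{i,j}k_{ij}\big\{\zeta(\xi_i)(A_e\mf q_{q_i})(\xi_i)-\hat Y(\xi_i)\cdot M_{ij}\hat Y(\xi_j)\big\}+O(\delta K^4\mc T+\ep).
\]
By the last statement of Lemma \ref{gauss}, the bilinear sum has expectation $O(\delta K^4)$. The first sum equals
\[
\lambda\theta\sum_i\zeta(\xi_i)\big\{\mf p_{q_i}+\Delta_i(A_e\mf q_x)\big\}(\xi_i).
\]
The elements of $\mc P$ are odd, so their products with $\zeta$ are centered. The same statement and Lemma \ref{two}(i) bound the expectation of the terms with $\Delta_i$ by $C\delta K^3$. Since $\E\mc T\le C$, all errors are $O(\kappa)$.
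\end{proof}

\section{Boundary conditions}
\label{s5}

The current $J_\Sigma$ measures the difference between the momentum which the collisions give to the solids and the momentum which the viscous stress should give them. It is bounded, but the force $\mf f_{J_\Sigma}$ is of order $\ep^{-1}$.

\begin{proposition}\label{bdry}
In both regimes, $\Lambda(J_\Sigma)\approx0$.
\end{proposition}

\begin{proof}
In regime (a), the collisions with the solids are frequent enough to carry this current. By \eqref{layer},
\[
\E\|F^{J_\Sigma}\|^2\le\frac C\alpha\,\E\Big[\frac1N\sum_i|\xi_i|^2\mb 1\{r(q_i)\le\ep\}+\ep^2|V|^2\Big]\le\frac{C\ep}\alpha\le C\kappa^2.
\]
Since $[U]=0$, we also have $I(J_\Sigma)=O(\ep)$. The claim follows from \eqref{small} and Lemma \ref{lemJ}.

Consider regime (b). By \eqref{J0}, for $y\in\Sigma$ we have $J_\Sigma=J_*(\bar x,z)+O(\ep)$, where
\[
J_*(\bar x,z)=2\beta\,[U](\bar x)\cdot e-\frac\nu{\nu_c}|z|\,e\cdot D(\bar x)e.
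\]
For $\tau\ge0$ define
\[
g(\bar x,\tau)=\lambda\int_{z\cdot n>\tau}k(z)J_*(\bar x,z)\,e\,dz,\qquad
\Gamma(\bar x,\tau)=\int_\tau^\infty g(\bar x,\tau')\,d\tau'.
\]
These functions are Lipschitz in $\tau$, smooth in the other variables, and vanish for $\tau\ge1$. Write $\tau(x)=r(x)/\ep$, and $g(x)$ for $g(\bar x,\tau(x))$. By the remark preceding \eqref{flat}, $\mf f_{J_\Sigma}=\ep^{-1}g+O(\mb 1\{r\le\ep\})$. Thus, by \eqref{lin} and \eqref{flat},
\begin{equation}\label{e2}
\Lambda(J_\Sigma)\approx\frac1{\ep N}\sum_iw_i\cdot g(q_i)-\int_{\partial\mc F}W\cdot\Gamma(\bar x,0).
\end{equation}
By \eqref{const}, $\Gamma(\bar x,0)=b[U]-2\nu Dn$. The Navier condition \eqref{bcU} says precisely that
\begin{equation}\label{nav}
\Gamma_{\tan}(\bar x,0)=\int_0^1g_{\tan}(\bar x,\tau)\,d\tau=0.
\end{equation}

The normal part of \eqref{e2} is a pressure. The field $R(x)=\Gamma(\bar x,\tau(x))\cdot n(\bar x)$, extended by zero, satisfies the assumptions of Lemma \ref{press}, and
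\[
\nabla R=-\ep^{-1}(g\cdot n)\,n+O(\mb 1\{r\le\ep\}).
\]
Add $\Pi(R)\approx0$ to \eqref{e2}. By \eqref{nav} the boundary integrals cancel, and
\begin{equation}\label{e3}
\Lambda(J_\Sigma)\approx\frac1{\ep N}\sum_iw_i\cdot g_{\tan}(q_i).
\end{equation}

The tangential force has zero integral across the layer, so it can be produced by collisions inside the gas. Let
\[
\bar k(s)=\int_{\R^{d-1}}k(z',s)\frac{(z'_1)^2}{|z'|^2+s^2}\,dz'.
\]
This function is even, and it is positive and Lipschitz on $[-3/4,3/4]$. For a tangent vector $w$, the integral of $k(z)(w\cdot e)e$ over the plane $z\cdot n=s$ is $\bar k(s)w$. Fix a smooth probability density $\phi$ supported in $[1/4,3/4]$. For $x,y\in\mc F$ with $\tau=\tau(x)\le1$ and $\tau'=\tau(y)\le1$, set
\[
J_2(x,y)=\frac{e\cdot\{g_{\tan}(\bar x,\tau)\,\phi(\tau')-g_{\tan}(\bar y,\tau')\,\phi(\tau)\}}{\lambda\,\bar k(\tau-\tau')},
\]
and let $J_2=0$ otherwise. The numerator vanishes unless $|\tau-\tau'|\le3/4$. Hence $J_2$ is bounded, and Lipschitz in $(\bar x,\bar y,\tau,\tau')$ for fixed $e$. It is also symmetric. By Lemma \ref{lemJ}, $\Lambda(J_2)\approx0$.

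To compute $\mf f_{J_2}(x)$, use $\bar y=\bar x+O(\ep)$ and $\tau'=\tau-z\cdot n+O(\ep)$, and integrate first over the planes on which $z\cdot n$ is constant. Up to an error $O(\mb 1\{r\le\ep\})$, we obtain
\[
\frac1\ep\int_0^1\big\{g_{\tan}(\bar x,\tau)\phi(\tau')-g_{\tan}(\bar x,\tau')\phi(\tau)\big\}\,d\tau'=\frac1\ep\,g_{\tan}(\bar x,\tau),
\]
where we used \eqref{nav}. By \eqref{lin} and \eqref{e3}, $\Lambda(J_\Sigma)\approx\Lambda(J_2)\approx0$.
\end{proof}

\section{Static estimates}
\label{s6}

It remains to prove Lemmas \ref{one}, \ref{two} and \ref{gauss}. They combine the entropy inequality with concentration bounds, in the manner of \cite{bl,jme}. We use two principles.

\smallskip
\noindent(E1) If $\int e^{(Y-A)/\theta}dG_t\le1$ for functions $Y$ and $A$, then $\E Y\le\mc H+\E A$. The same holds with $G$ in place of $G_t$ and $2C_0$ in place of $\mc H$.

\smallskip
\noindent(E2) If $\int e^{Y/\theta}dG\le e^{C/\theta}$, then $\E(Y^+)^2\le C'$.

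\smallskip
The first is the entropy inequality. For the second, \eqref{L2} at time $t$ gives $\mu_t(Y>s)\le e^{C_0/\theta}G(Y>s)^{1/2}\le e^{(2C_0+C-s)/2\theta}$.

\begin{proof}[Proof of Lemma \ref{one}]
Let $Y$ be the difference in the statement, and $\bar h=\int_{\mc F}E_\xi h$. Then $Y/(\ep A\theta)$ is the sum of the variables $\ep\{h(q_i,\xi_i)-\bar h\}/A$. Under $G$, given $X$, these are independent, centered, bounded by $2$, and of variance at most $\ep^2$. Hence $\int\exp\{\pm Y/(\ep A\theta)\}\,dG\le e^{CN\ep^2}=e^{C/\theta}$, and (E2) applies.

Gaussian integration gives
\begin{equation}\label{tail}
\int e^{|W|^2/4\theta}dG_t\le C,\qquad
\int e^{\mc T/8\theta}dG_t\le\exp\{CNe^{-cK^2}\}\le e^{C\ep/\theta},
\end{equation}
and the second bound holds under $G$ as well. The estimate on $|W|^2+\mc T$ follows from (E1). Finally, the exponential of $\frac14\sum_i(1+|\xi_i|^2)\mb 1\{r(q_i)\le l\}$ has integral at most $e^{CNl}$ under $G$. By (E1), the left hand side of \eqref{layer} is at most $C(\ep^2+l)$.
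\end{proof}

\begin{proof}[Proof of Lemma \ref{two}]
Write $N_\ep=N\ep^d\ge1$. For a function $h(x,\xi,y,\xi')$ bounded by $1$, let
\[
\hat\Delta_i=\frac1N\sum_{j\ne i}k_\ep(q_i-q_j)h(q_i,\xi_i,q_j,\xi_j)
-\int_{\mc F}k_\ep(q_i-y)E_\xi h(q_i,\xi_i,y,\cdot)\,dy,
\]
and $Y_i=\hat\Delta_i^2\wedge1$. We claim that, for some $c>0$,
\begin{equation}\label{pois}
\theta\log\int\exp\Big\{c\sum_iY_i\Big\}\,dG\le C(\gamma+\ep).
\end{equation}

Fix $X$, and replace the marked points $(q_i,\xi_i)$ by a Poisson process of intensity $N$ on $\mc F$ with Gaussian marks. This process has exactly $N$ points with probability at least $cN^{-1/2}$. The replacement therefore costs $C\theta\log N$, which is at most $C\ep$ because $N\ge\ep^{-4}$. Divide $\R^d$ into cubes of side $\ep$. For a cube $\mc Q$, let $Y_{\mc Q}$ be the sum of the $Y_i$ over $q_i\in\mc Q$. These variables split into $3^d$ families of independent ones. Since $\theta\ep^{-d}=\gamma$, H\"older's inequality reduces \eqref{pois} to a uniform bound on the mean of $e^{cY_{\mc Q}}$ for small $c$.

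Let $M$ be the number of points in $\mc Q$, and $L=\lceil4N_\ep\rceil$. If $M>L$ and $c\le1/2$, then $e^{cY_{\mc Q}}\le e^{M-2N_\ep}$, which has mean at most $1$. If $M\le L$, convexity gives
\[
e^{cY_{\mc Q}}\le1+\frac1L\sum_{q_i\in\mc Q}e^{cLY_i}.
\]
By Mecke's formula, it suffices to bound the mean of $e^{cLY_i}$ for a point added to the process. For such a point, $\hat\Delta_i$ is a centered Poisson integral whose jumps and variance are $O(1/N_\ep)$. By Bernstein's inequality, $|\hat\Delta_i|>s$ has probability at most $2e^{-c'N_\ep s^2}$ for $s\le1$. This proves \eqref{pois}.

Let $\mc B$ be $\theta$ times the number of bad particles. For $h=1$, a bad particle has $Y_i=1$. The positions have the same law under $G$ and $G_t$. Therefore (E1), (E2), \eqref{pois} and \eqref{tail} give
\begin{equation}\label{bad}
\E\mc B\le C(\mc H+\gamma+\ep),\qquad \E[\mc B^2+\mc T^2]\le C.
\end{equation}
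A set of diameter less than $\ep$ which contains a good particle contains at most $CN_\ep$ particles. Hence every ball of radius $\ep$ contains at most $CN_\ep$ good particles. In particular, $\max_i\rho_i\le C(1+\ep^{2-d}\mc B)$.

To prove (i), note that $|\Delta_i(h)|\le1$ if $i$ is bad. If $i$ is good, then $|\hat\Delta_i|\le3$ and $|\Delta_i(h)-\hat\Delta_i|\le\rho_i'\le2$, where $\rho_i'$ is the contribution of the bad particles to $\rho_i$. By the previous paragraph, the sum of $\rho_i'$ over the good particles is at most $C\mc B/\theta$. Thus $\theta\sum_i|\Delta_i(h)|^2\le C\theta\sum_iY_i+C\mc B$. As $h$ depends only on positions, \eqref{pois} holds under $G_t$, and (i) follows from (E1).

The integral in (ii) is at most $CK^2\ep^2(\mc B+\mc T)\max_i\rho_i$. By \eqref{bad}, its expectation is at most $CK^2\ep^{4-d}\le CK^2\ep$.

For (iii), multiply $h$ by $\mb 1\{|\xi|^2+|\xi'|^2\le K^2\}$. This changes the Gaussian integral by $O(\ep)$ and makes $h$ bounded by $CK^4$. By (ii), we may then integrate over all pairs at a cost $C\ep K^6$. Divide $h$ by $CK^4$, so that it is bounded by $1$. Since $|\hat\Delta_i|\le1+\rho_i$,
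\[
\frac1N\sum_i|\hat\Delta_i|\le3\ep\Big(\theta\sum_iY_i\Big)^{1/2}+C\ep^2\mc B\max_i\rho_i.
\]
By \eqref{pois}, (E1) and \eqref{bad}, the right hand side has expectation $O(\ep)$. This replaces the sum over $j$ by an integral. Lemma \ref{one} does the same for the sum over $i$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gauss}]
Condition on the positions and on $V$. The vectors $Y_i=\eta_i$ under $G_t$, and the vectors $Y_i=Y(\xi_i)$ under $G$, are independent and centered. In both cases $e^{c\cdot Y_i}$ has mean at most $e^{|c|^2/2}$ for every vector $c$. By (E1), this gives \eqref{g1}.

If $M_i$ is traceless and of norm at most $1$, the Gaussian mean of $\exp\{\pm\eta_i\cdot M_i\eta_i/4\}$ is at most $e^{C|M_i|^2}$. This gives \eqref{g3}.

For \eqref{g2}, let $\mb M$ be the matrix with blocks $k_{ij}M_{ij}$. Its diagonal blocks vanish. Its norm is at most $2$ by Schur's test, and its squared Hilbert--Schmidt norm is at most $C\sum_{i,j}k_{ij}^2\le C\ep^{-d}$. We follow the proof of the Hanson--Wright inequality \cite[Chapter 6]{v}. Let $\mb Y=(Y_i)$, and let $\mb Y'$ be an independent copy. By decoupling, the mean of $\exp\{s\,\mb Y\cdot\mb M\mb Y\}$ is at most that of $\exp\{4s\,\mb Y\cdot\mb M\mb Y'\}$. The sub-Gaussian bound allows us to replace $\mb Y'$, and then $\mb Y$, by standard Gaussian vectors. The mean is thus at most $\det(I-16s^2\mb M^T\mb M)^{-1/2}$. For $s=\pm1/16$ this is bounded by $\exp\{C\ep^{-d}\}=e^{C\gamma/\theta}$, and (E1) completes the proof.
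\end{proof}

\end{document}
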